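\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={15cm,25cm},centering]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumptions}[thm]{Assumptions}
\numberwithin{equation}{section}
\def\cact{\mathsf{Cact}}
\def\Sol{\mathsf{Sol}}
\def\sgn{\mathsf{sgn}}
\def\sw{\mathsf{w}}
\def\tw{\widetilde{\mathsf{w}}_I}
\def\cL{\mathcal{L}}
\def\CC{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\ZZ{\mathbb{Z}}

\title{Cells, cacti, and the monodromy of Gaudin eigenlines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Losev--Bonnaf\'e action of the cactus group on a finite Coxeter group is the monodromy of the eigenlines of the Gaudin operators, as conjectured by Halacheva, Kamnitzer, Rybnikov and Weekes. We also prove an affine version. It shows that the eigenlines of quantum multiplication on the Springer resolution are permuted like the right cells in the lowest two-sided cell, confirming in this case a prediction of Bezrukavnikov and Okounkov. Unequal parameters are allowed, and Lusztig's conjectures $\mathsf{P1}$--$\mathsf{P15}$ are not assumed.
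\end{abstract}

\section{Introduction}

Let $(W,S)$ be a Coxeter system. Losev~\cite{Los} (for Weyl groups) and Bonnaf\'e~\cite{Bon} (in general) constructed an action of the cactus group $\cact(W)$ on $W$ that permutes Kazhdan--Lusztig cells. An algebraic description of this action was proposed by Rouquier and White~\cite{RW} and established by Dos Santos and Parkinson~\cite{DP}: the generator $\gamma_I$ acts as the crystal limit of an element $\tw$ of the Hecke algebra, obtained by unitarising $T_{\sw_I}$.

The cactus group is also the equivariant fundamental group of a real De Concini--Procesi model~$X$. Its actions are therefore covering spaces, and one wants to know which covering gives the Losev--Bonnaf\'e action. In the introduction to~\cite{HKRW}, Halacheva, Kamnitzer, Rybnikov and Weekes conjectured that it is formed by the eigenlines of a family of commuting operators on the group algebra. These are the \emph{Gaudin operators} from the Calogero--Moser theory of Bonnaf\'e and Rouquier~\cite{BR}. For $W$ finite and $x,y$ regular vectors, they act on $\CC W=\bigoplus_w\CC e_w$ by
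$$
D_\xi(x)e_w=\langle\xi,wy\rangle e_w-\sum_{\alpha>0}c_\alpha\frac{\alpha(\xi)}{\alpha(x)}\,e_{s_\alpha w}.
$$
For symmetric groups the link between these eigenlines, cacti and cells is known \cite{Wh,HKRW,BGW}. The proofs use Schur--Weyl duality and the combinatorics of tableaux or crystals.

Bezrukavnikov and Okounkov expect the same phenomenon for the quantum cohomology of symplectic resolutions. In the form given by Kamnitzer and Rybnikov~\cite{KR}, the eigenlines of quantum multiplication over the compact real torus should be permuted by a crystal limit of the unitarised wall-crossing operators. For the Springer resolution the relevant operators are trigonometric Gaudin operators~\cite{BMO}, and the relevant Coxeter group is affine.

We treat the finite and affine cases together. Our main result, Theorem~\ref{thm:main}, gives the following.
\begin{enumerate}
\item[(1)] The Gaudin eigenlines extend across the boundary to a covering of $X$.
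\item[(2)] For every finite Coxeter group and every positive weight function, the monodromy of this covering is the Losev--Bonnaf\'e action on $W$.
\item[(3)] For the Springer resolution, the monodromy is the Losev--Bonnaf\'e action on the right cells in the lowest two-sided cell of the affine Weyl group.
\end{enumerate}
The theorem also covers the modules induced from the Steinberg character of any Levi subalgebra, for all real inducing parameters in the corresponding open face. It does not cover modules induced from other discrete series.

The proof goes through the Knizhnik--Zamolodchikov connection $d-it\sum_jD_{\xi_j}dx_j$, whose flat sections form a module for the Hecke algebra with parameter $q=e^{\pi t}$. For real $t$ the transport along real paths is unitary, and the crystal limit $q\to\infty$ is an adiabatic limit. In Section~\ref{sec:adiabatic} we show that this limit behaves well at the boundary of $X$, which proves (1). In Section~\ref{sec:crossing} we identify $\tw$ with transport across the boundary. In Sections~\ref{sec:recessive} and~\ref{sec:all} we show that the standard basis of the Hecke module consists of the solutions that decay fastest in suitable imaginary directions, and that these converge to the eigenlines. Section~\ref{sec:main} assembles the proof, and Section~\ref{sec:example} treats $\tilde{\mathsf A}_2$.

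The idea of relating Gaudin eigenvectors to crystal bases through asymptotic solutions is due to Varchenko~\cite{Var}. Rybnikov~\cite{Ryb} used it to compute the cactus monodromy for $\mathfrak{sl}_2$. Deducing simplicity of the spectrum from cyclicity and self-adjointness follows Mukhin, Tarasov and Varchenko~\cite{MTV}.

\begin{assumptions}
The group $W$ is a finite Coxeter group or an irreducible affine Weyl group, with a weight function $\varphi:S\to\ZZ_{>0}$. In the affine case parallel walls have equal weights. This is automatic except in type $\tilde{\mathsf C}_n$ ($n\geq1$), where it means that the two end nodes have the same weight. Properties $\mathsf{P1}$--$\mathsf{P15}$ are needed only to compare Lemma~\ref{lem:rho} with the original definition of the action. They are known in the equal parameter case, which is the setting of the conjectures above.
\end{assumptions}

\section{Background and preliminaries}

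In this section we fix notation for cactus groups, Hecke algebras and Gaudin operators, and recall the Knizhnik--Zamolodchikov connection.

\subsection{Coxeter groups and cactus groups}\label{sec:cacti}

Let $\Phi$ be a root system in a Euclidean space $V$, with finite reflection group $W_0$, positive roots $\Phi^+$ and simple reflections $S_0$. Write $\alpha(x)=\langle\alpha,x\rangle$. In the \emph{finite case}, $W=W_0$ and the walls are the hyperplanes $\alpha(x)=0$. In the \emph{affine case}, $\Phi$ is crystallographic, $W=Q^\vee\rtimes W_0$, and the walls are the hyperplanes $\alpha(x)=n$ with $n\in\ZZ$.

Let $C$ be the open fundamental chamber or alcove, and let $V^\circ$ be the complement of the walls. Let $\bar w\in W_0$ be the linear part of $w\in W$. For $s\in S$, let $\alpha_s\in\Phi$ be the root normal to the wall of $s$ and pointing into $C$. There is a $W_0$-invariant function $\alpha\mapsto c_\alpha$ with $c_{\alpha_s}=\varphi(s)$.

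Throughout, $I\subseteq S$ is connected and spherical, and $\sw_I$ is the longest element of $W_I$. The cactus group is generated by involutions $\gamma_I$. These commute when the subsets are disjoint and commute, and they satisfy $\gamma_I\gamma_{I'}\gamma_I=\gamma_{\sw_II'\sw_I}$ for $I'\subseteq I$.

Let $X$ be the real wonderful model~\cite{DCP}, obtained from $V$ by blowing up the intersections of walls with irreducible stabiliser, in order of increasing dimension. It is a real analytic manifold, and $X\setminus V^\circ$ is a normal crossing divisor. Its $W$-equivariant fundamental group is $\cact(W)$, with the following generators~\cite{DJS}. Choose $x_I$ in the open face of $C$ fixed by $W_I$. Let $\varpi_I$ be the vector in the span of $\{\alpha_s\mid s\in I\}$ with $\alpha_s(\varpi_I)=1$ for all $s\in I$. For small $u_0>0$ put
\begin{equation}\label{eq:arc}
x(u)=x_I+u\varpi_I\qquad(|u|\leq u_0).
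\end{equation}
Then $x(u_0)\in C$ and $\sw_Ix(-u)=x(u)$. The real arc lifts to $X$. The loop $\gamma_I$ follows it from $u_0$ to $-u_0$, and then applies $\sw_I$.

\subsection{The Hecke algebra and the Losev--Bonnaf\'e action}

For real $q>1$ let $H$ be the Hecke algebra of $W$, with standard basis $(T_w)$ and relations $(T_s-q^{\varphi(s)})(T_s+q^{-\varphi(s)})=0$. Let $H_I$ be the subalgebra corresponding to $W_I$. Give it the inner product for which the $T_v$ are orthonormal, so that multiplication by each $T_s$ is self-adjoint. The element of \cite{RW} and \cite[Definition~3.3]{DP} is
$$
\tw=T_{\sw_I}(T_{\sw_I}^2)^{-1/2}\in H_I,
$$
with the positive square root. It is an orthogonal involution.

\begin{lemma}\label{lem:rho}
There is an involution $\rho_I$ of $W_I$ such that $\tw T_v\to\pm T_{\rho_I(v)}$ as $q\to\infty$, for all $v\in W_I$. It preserves right descent sets.
\end{lemma}

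\begin{proof}
We use the orthogonality argument of \cite{DP}. The eigenvalues of $T_{\sw_I}^2$ have the form $q^{2m}$ with $m\in\ZZ$, by \cite[Theorem~9.2.2]{GP}. Lagrange interpolation then shows that the matrix entries of $\tw$ are rational functions with expansions in $\ZZ((q^{-1}))$. They are bounded, so the matrix converges to an orthogonal integer matrix, that is, to a signed permutation matrix. The limit commutes with the limit of right multiplication by $q^{-\varphi(s)}T_s$, which is the projection onto the span of $\{T_v\mid vs<v\}$.
\end{proof}

The \emph{Losev--Bonnaf\'e action} on $W$ is
\begin{equation}\label{eq:LB}
\gamma_I\cdot vw'=\rho_I(v)w'\qquad\text{for $v\in W_I$ and $w'$ of minimal length in $W_Iw'$}.
\end{equation}
Under $\mathsf{P1}$--$\mathsf{P15}$, \cite[Theorem~3.12]{DP} shows that $\rho_I$ is the Mathas--Lusztig involution. Thus (\ref{eq:LB}) is the action of \cite{Los,Bon} that permutes right cells.

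\begin{defn}\label{defn:action}
Any $y'\in V$ can be written uniquely as $y'=\bar vy''$, where $\alpha_s(y'')\geq0$ for all $s\in I$ and $v\in W_I$ has minimal length. We set
$$
\gamma_I\cdot y'=\overline{\rho_I(v)}\,y''.
$$
\end{defn}

\subsection{Gaudin operators}

In the finite case put $\kappa=0$ and $f(z)=1/z$. In the affine case put $\kappa=2\pi i$ and $f(z)=\pi(\cot\pi z+i)$. Let $\HH$ be the algebra generated by $W_0$ and commuting elements $Y_\xi$, linear in $\xi\in V$, with
$$
s_\alpha Y_\xi-Y_{s_\alpha\xi}s_\alpha=\kappa c_\alpha\alpha(\xi)\qquad\text{for simple roots $\alpha\in\Phi^+$}.
$$
The elements $\tilde Y_\xi=Y_\xi-\frac\kappa2\sum_{\alpha>0}c_\alpha\alpha(\xi)s_\alpha$ satisfy $w\tilde Y_\xi w^{-1}=\tilde Y_{w\xi}$ for $w\in W_0$. For $x\in V_\CC$ off the complexified walls, the \emph{Gaudin operators} are
$$
D_\xi(x)=Y_\xi-\sum_{\alpha>0}c_\alpha\alpha(\xi)f(\alpha(x))s_\alpha .
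$$
They commute with each other, and $\bar wD_\xi(x)\bar w^{-1}=D_{\bar w\xi}(wx)$ for $w\in W$; see \cite{Ch91,Op}. The $1$-form $\omega$ with $\omega(\xi)=D_\xi$ is closed.

Fix $J\subseteq S_0$. Let $V_J$ be the open face of the dominant cone with stabiliser $W_J$, and let $y\in V_J$. Let $M$ be the $\HH$-module induced from the character $\chi_y$ of the subalgebra generated by $W_J$ and the $Y_\xi$, where
$$
\chi_y(s)=-1\quad(s\in J),\qquad \chi_y(Y_\xi)=\langle\xi,y\rangle-\frac\kappa2\sum_{\alpha\in\Phi_J^+}c_\alpha\alpha(\xi).
$$
As a $W_0$-module, $M=\mathrm{Ind}_{W_J}^{W_0}\sgn$, with its usual inner product. It is the orthogonal sum of the lines $M_{wy}=\CC\,w\otimes1$, indexed by the orbit $W_0y$. Computing on $M_y$ and using equivariance gives, for $y'\in W_0y$ and $e\in M_{y'}$,
\begin{equation}\label{eq:explicit}
\tilde Y_\xi e=\langle\xi,y'\rangle e-\frac\kappa2\sum_{\alpha>0}c_\alpha\alpha(\xi)\,\sgn(\alpha(y'))\,s_\alpha e,
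\end{equation}
where $\sgn(0)=0$. Thus $\tilde Y_\xi$ is self-adjoint. Since $f-\kappa/2$ is real on the real axis, $D_\xi(x)$ is self-adjoint for $x\in V^\circ$.

\subsection{The Knizhnik--Zamolodchikov connection}

For $t>0$ the equation $d\Psi=it\omega\Psi$ is integrable and $W$-equivariant. Let $\Sol$ be its space of $M$-valued solutions on $C$. Transport along real paths in $C$ is unitary, so $\Sol$ inherits an inner product from $M$.

The Artin group of $W$ is the equivariant fundamental group of the complement of the complexified walls~\cite{vdL}, and so it acts on $\Sol$. The positive lift of $\sw_I$ acts by
\begin{equation}\label{eq:halfturn}
(T_{\sw_I}\Psi)(x(u))=\bar\sw_I\Psi(x(-u)),
\end{equation}
where $\Psi$ is continued along (\ref{eq:arc}) through the half plane $\mathrm{Im}\,u>0$. This action factors through $H$ with $q=e^{\pi t}$, as we recall in Proposition~\ref{prop:crossing}.

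\section{Proof of main theorem}

We first construct the covering and express its monodromy as a limit of the elements $\tw$ acting on $\Sol$. We then find a standard basis of $\Sol$ that converges to the eigenlines.

\subsection{Simplicity of the spectrum}

\begin{lemma}\label{lem:simple}
For $x\in V^\circ$ the operators $D_\xi(x)$, $\xi\in V$, have simple joint spectrum on $M$.
\end{lemma}

\begin{proof}
The algebra $\HH$ is generated by the unitary operators in $W_0$ and the self-adjoint operators $\tilde Y_\xi$, so $M$ is semisimple. The real parts of the joint eigenvalues of the $Y_\xi$ are the points of $W_0y$, each occurring once. So the generating line $M_y$ is a generalised eigenspace, and $M$ is irreducible.

By Frobenius reciprocity there is a nonzero $m\in M$ on which $W_0$ acts by the sign character. Then $M=\CC[Y]m$. The subspace obtained from polynomials of degree at most $k$ is $W_0$-stable, and $D_\xi(x)-Y_\xi\in\CC W_0$. By induction on $k$, the vector $m$ is cyclic for the $D_\xi(x)$. Commuting self-adjoint operators with a cyclic vector have simple joint spectrum.
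\end{proof}

Fix $x\in C$ and let $y$ tend to infinity along a ray in $V_J$. By (\ref{eq:explicit}) the eigenlines converge to the lines $M_{y'}$. Since $C\times V_J$ is convex, this labels the eigenlines continuously as $\ell_{y'}(x)$, for all $x\in C$ and $y\in V_J$, with $y'\in W_0y$.

\subsection{Adiabatic transport and the boundary}\label{sec:adiabatic}

Near a point of $X$ choose coordinates $z_j$ in which the boundary is $z_1\cdots z_k=0$. The equation of each wall is then a monomial times a unit, so
\begin{equation}\label{eq:log}
\omega=\sum_{j\leq k}\Omega_j\frac{dz_j}{z_j}+(\text{an analytic $1$-form}),
\end{equation}
where the $\Omega_j$ are constant commuting self-adjoint operators. The results of this subsection hold for any closed form with this local shape whose values on the real locus are commuting self-adjoint operators with simple joint spectrum.

Let $(f_a)$ be a local orthonormal frame of joint eigenvectors on $V^\circ$, with $\omega f_a=p_af_a$. The real $1$-forms $p_a$ are distinct at each point.

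\begin{lemma}\label{lem:prop}
For $a\neq b$, the $1$-form $\langle df_b,f_a\rangle$ is a function multiple of $p_b-p_a$.
\end{lemma}

\begin{proof}
Differentiating $D_\eta f_b=p_b(\eta)f_b$ gives
$$
\langle(\partial_\xi D_\eta)f_b,f_a\rangle=(p_b-p_a)(\eta)\,\langle\partial_\xi f_b,f_a\rangle .
$$
The left side is symmetric in $\xi$ and $\eta$, because $\omega$ is closed.
\end{proof}

The next lemma is a form of the adiabatic theorem in which one endpoint may lie on the boundary.

\begin{lemma}\label{lem:adiabatic}
Let $z:[0,u_0]\to X$ be an analytic arc with $z(u)\in V^\circ$ for $u>0$.
\begin{enumerate}
\item[(1)] There is an orthonormal frame $(f_a(u))$, analytic on $[0,u_0]$, of joint eigenvectors for $u>0$. The vectors $f_a(0)$ are eigenvectors of the residues $\Omega_j$ at $z(0)$.
\item[(2)] Let $R_t(u)\Lambda_t(u)$ be a fundamental solution along the arc for $u>0$. Suppose that $\Lambda_t(u)$ is unitary and diagonal in the basis $(f_a(0))$, and that $R_t(u)\to1$ as $u\to0$. Then for each $u>0$ the line $\CC R_t(u)f_a(0)$ converges to $\CC f_a(u)$ as $t\to\infty$.
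\end{enumerate}
In particular, transport along an analytic arc in $V^\circ$ takes eigenlines to their continuations in the limit $t\to\infty$.
\end{lemma}

\begin{proof}
(1) The operators $\omega(z_j\partial_j)$ for $j\leq k$ and $\omega(\partial_j)$ for $j>k$ are analytic in $u$ near $0$. Some constant real combination of them has simple spectrum for small $u>0$. Rellich's theorem \cite[II.6.2]{Kato} gives an analytic orthonormal eigenframe for this combination, and the frame diagonalises them all. At $u=0$ we have $\omega(z_j\partial_j)=\Omega_j$.

(2) Adjust phases so that $\langle f_a',f_a\rangle=0$, and let $F(u)$ be the matrix with columns $f_a(u)$. Let $\phi_a$ be a primitive of $p_a$ along $(0,u_0]$, and put $\phi=\mathrm{diag}(\phi_a)$. Then $Fe^{it\phi}U$ is a solution if and only if $U'=B_tU$, where
$$
(B_t)_{ab}=-\langle f_b',f_a\rangle\,e^{it(\phi_b-\phi_a)}.
$$
The matrix $B_t$ is skew-adjoint and bounded uniformly in $u$ and $t$. So there is a unitary solution $U_t$, continuous on $[0,u_0]$, with $U_t(0)=1$.

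If $\phi_b-\phi_a$ is constant then $(B_t)_{ab}=0$, by Lemma~\ref{lem:prop}. Otherwise its critical points in $(0,u_0]$ are isolated, and the Riemann--Lebesgue lemma applies. Hence $K_t(u)=\int_0^uB_t$ tends to $0$ uniformly as $t\to\infty$. Integration by parts gives
$$
U_t(u)=1+K_t(u)U_t(u)-\int_0^uK_tB_tU_t,
$$
so $U_t\to1$ uniformly.

Finally, $(R_t\Lambda_t)^{-1}Fe^{it\phi}U_t$ is independent of $u$. Letting $u\to0$ shows that it equals $F(0)$ times a diagonal matrix. So $R_t(u)f_a(0)$ is proportional to the $a$th column of $F(u)e^{it\phi(u)}U_t(u)$, which proves (2). For an arc in $V^\circ$, take $\Lambda_t=1$.
\end{proof}

\begin{prop}\label{prop:cover}
The closure in $X\times\mathbb P(M)$ of the set of joint eigenlines over $V^\circ$ is a covering of $X$ of degree $\dim M$.
\end{prop}

\begin{proof}
Work in a small box around a boundary point $z=0$, with $\omega$ as in (\ref{eq:log}). The eigenvalues of the residues $it\Omega_j$ are imaginary, so the connection is non-resonant. It therefore has a fundamental solution $R_t(z)\prod_j|z_j|^{it\Omega_j}$ with $R_t$ analytic and $R_t(0)=1$.

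Fix an orthant, a point $z^*$ in it, and a branch $\ell$ of eigenlines over it. Let $\ell_0$ be a limit value of $\ell$ at $0$. The graph of $\ell$ is semianalytic, so by the curve selection lemma $\ell_0$ is the limit of $\ell$ along an analytic arc $z(u)$. By Lemma~\ref{lem:adiabatic}, the line $R_t(z(u_0))\ell_0$ converges to $\ell(z(u_0))$. Now apply the lemma to an arc from $z(u_0)$ to $z^*$. Since $\ell_0$ is an eigenline of each $\Omega_j$, we find that $R_t(z^*)\ell_0\to\ell(z^*)$.

The operator $R_t(z^*)$ is unitary, because real transport is unitary and $R_t(0)=1$. Hence
$$
\ell_0=\lim_{t\to\infty}R_t(z^*)^{-1}\ell(z^*),
$$
which does not depend on the arc. So $\ell$ has a limit at $0$, and likewise at every boundary point of the orthant. Thus the eigenlines extend continuously, as an orthogonal frame of lines, to each closed orthant.

The frames from two adjacent orthants agree at general points of their common wall, by Rellich's theorem applied to a transversal arc. By continuity they agree on the whole wall, and so they glue.
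\end{proof}

The covering is $W$-equivariant, so $\cact(W)$ acts by monodromy on the set of eigenlines $\{\ell_{y'}\mid y'\in W_0y\}$. We write this action as $\gamma_I\cdot\ell_{y'}$.

\subsection{The element $\tw$ as transport across the boundary}\label{sec:crossing}

\begin{prop}\label{prop:crossing}
The operators $T_s$ on $\Sol$ are self-adjoint and make $\Sol$ an $H$-module with $q=e^{\pi t}$. Identify $\Sol$ with $M$ by evaluation at $x(u_0)$. Then $\tw$ is unitary, and $\tw\ell_{y'}\to\gamma_I\cdot\ell_{y'}$ as $t\to\infty$.
\end{prop}

\begin{proof}
Let $\Omega_I=\sum c_\alpha s_\alpha$, summed over the linear parts of the reflections in $W_I$. It commutes with $\bar\sw_I$. The restriction of $\omega$ to (\ref{eq:arc}) has residue $-\Omega_I$ at $u=0$. So the solutions are
$$
\Psi(x(u))=R_t(u)\,u^{-it\Omega_I}m\qquad(m\in M),
$$
where $R_t$ is holomorphic, $R_t(0)=1$, and $R_t(u)$ is unitary for real $u$. Equivariance and the uniqueness of $R_t$ give $\bar\sw_IR_t(-u)=R_t(u)\bar\sw_I$.

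Replacing $u$ by $e^{\pi i}u$ multiplies $u^{-it\Omega_I}$ by $q^{\Omega_I}$. By (\ref{eq:halfturn}), in the isometric coordinate $m$ we therefore have
$$
T_{\sw_I}=\bar\sw_I\,q^{\Omega_I},\qquad T_{\sw_I}^2=q^{2\Omega_I}.
$$
For $I=\{s\}$ this shows that $T_s$ is self-adjoint with eigenvalues in $\{q^{\varphi(s)},-q^{-\varphi(s)}\}$. For general $I$ it shows that $\tw=\bar\sw_I$ in this coordinate. After evaluation at $x(u_0)$ this reads
$$
\tw=\bar\sw_I\,R_t(-u_0)R_t(u_0)^{-1}.
$$
Apply Lemma~\ref{lem:adiabatic} to the two halves of the arc, with one Rellich frame on $[-u_0,u_0]$. It shows that, in the limit $t\to\infty$, the operator $R_t(-u_0)R_t(u_0)^{-1}$ carries each eigenline at $x(u_0)$ to its continuation at $x(-u_0)$. The claim follows from the description of $\gamma_I$ in Section~\ref{sec:cacti}.
\end{proof}

\subsection{Recessive lines}\label{sec:recessive}

Let $y'\in W_0y$. Let $\mathcal U_{y'}$ be the set of $x\in V_\CC$ such that the ray $x+i\sigma y'$, $\sigma\geq0$, misses the complexified walls. It is open and contains $V^\circ$. Along such a ray the equation is
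\begin{equation}\label{eq:ray}
\frac{d\Psi}{d\sigma}=-t\,D_{y'}(x+i\sigma y')\Psi .
\end{equation}
As $\sigma\to\infty$ the operator $D_{y'}(x+i\sigma y')$ has a limit. By (\ref{eq:explicit}), the limit acts on $e\in M_{y''}$ by
$$
e\mapsto\langle y',y''\rangle e-\frac\kappa2\sum_{\alpha>0}c_\alpha\alpha(y')\big(\sgn\,\alpha(y'')-\sgn\,\alpha(y')\big)s_\alpha e .
$$
If $\alpha(y')$ and $\alpha(y'')$ have opposite signs then $\langle y',s_\alpha y''\rangle>\langle y',y''\rangle$. If $\alpha(y'')=0$ then $s_\alpha e=-e$. So the limit is triangular, and its eigenvalues have real parts $\langle y',y''\rangle$. The largest of these is $|y|^2$. It occurs once, with eigenline $M_{y'}$.

By Perron's theorem \cite[Chapter~IV]{Cop}, (\ref{eq:ray}) has a unique line of solutions with $\sigma^{-1}\log\|\Psi\|\to-t|y|^2$, and their direction converges to $M_{y'}$. Let $\cL_{y'}(x)\subseteq M$ be the line of their initial values.

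Transport between nearby parallel rays is bounded uniformly in $\sigma$, so it preserves rates of decay. Hence $\cL_{y'}$ is a flat line subbundle on $\mathcal U_{y'}$. Its restriction to $C$ is a line in $\Sol$, which we also denote by $\cL_{y'}$. By construction $\bar w\cL_{y'}(x)=\cL_{\bar wy'}(wx)$ for $w\in W$.

\begin{lemma}\label{lem:hecke}
Let $s\in S$ and $y'\in W_0y$.
\begin{enumerate}
\item[(1)] If $\alpha_s(y')>0$ then $T_s\cL_{y'}=\cL_{\bar sy'}$.
\item[(2)] If $\alpha_s(y')=0$ then $T_s$ acts on $\cL_{y'}$ by $-q^{-\varphi(s)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $I=\{s\}$ in (\ref{eq:arc}), and suppose that $\alpha_s(y')\geq0$. Then the points $x(u)$ with $\mathrm{Im}\,u\geq0$ and $0<|u|\leq u_0$ lie in $\mathcal U_{y'}$. So (\ref{eq:halfturn}) and equivariance give $T_s\cL_{y'}=\cL_{\bar sy'}$. This proves (1), and shows that in case (2) the line $\cL_{y'}$ is an eigenline of $T_s$.

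In case (2) the vector $y'$ is fixed by $\bar s$, so we may compute $T_s$ on the translated arc $x(u)+i\sigma y'$. There $\omega$ has residue $-\varphi(s)\bar s$, and its regular part is bounded uniformly in $\sigma$. By the proof of Proposition~\ref{prop:crossing}, the $q^{\varphi(s)}$-eigenspace of $T_s$, evaluated at $x(u)+i\sigma y'$, is $(1+O(u))\ker(\bar s-1)$, uniformly in $\sigma$. Fix a small $u>0$. As $\sigma\to\infty$ the line $\cL_{y'}(x(u)+i\sigma y')$ converges to $M_{y'}\subseteq\ker(\bar s+1)$. So it does not lie in that eigenspace.
\end{proof}

\begin{lemma}\label{lem:large}
For each $x\in C$ there is a constant $b$ with the following property. If $|y-y''|^2\geq b|y|$ for all $y''\in W_0y\setminus\{y\}$, then $\cL_{y'}(x)\to\ell_{y'}(x)$ as $t\to\infty$. The convergence is uniform on compact sets of such $y$.
\end{lemma}

\begin{proof}
Write $D_{y'}(x+i\sigma y')=\Lambda+B(\sigma)$, where $\Lambda$ acts on $M_{y''}$ by $\langle y',y''\rangle$. The function $f$ is bounded on each vertical line $\mathrm{Re}\,z=\alpha(x)$. So $\|B(\sigma)\|$ is at most a constant times $|y|$, and $B$ is Lipschitz in $\sigma$. The gap below the top eigenvalue of $\Lambda$ is $g=\frac12\min|y-y''|^2$. Choose $b$ so that $\|B\|\leq g/10$.

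Let $e$ be a unit vector in $M_{y'}$, and write $B$ in blocks with respect to $M=\CC e\oplus e^\perp$. On the lines $\CC(e+\zeta)$ with $\zeta\in e^\perp$, equation (\ref{eq:ray}) becomes $-d\zeta/d\sigma=tN_\sigma(\zeta)$, where
$$
N_\sigma(\zeta)=(\Lambda-|y|^2)\zeta+B_{21}+B_{22}\zeta-(B_{11}+B_{12}\zeta)\zeta .
$$
We have $\|N_\sigma(0)\|\leq g/10$, and on the unit ball
$$
\mathrm{Re}\langle N_\sigma(\zeta)-N_\sigma(\zeta'),\zeta-\zeta'\rangle\leq-\tfrac g2\|\zeta-\zeta'\|^2 .
$$
So as $\sigma$ decreases, the flow preserves the unit ball and contracts it at rate at least $tg/2$. The ball contains a unique zero $\zeta_0(\sigma)$ of $N_\sigma$, and $\zeta_0$ is Lipschitz in $\sigma$.

The recessive solution $\zeta(\sigma)$ lies in the ball for large $\sigma$, and hence for all $\sigma\geq0$. Contraction now gives $\|\zeta(0)-\zeta_0(0)\|=O(1/t)$. Finally, $\CC(e+\zeta_0(0))$ is the top eigenline of $D_{y'}(x)$, which is $\ell_{y'}(x)$.
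\end{proof}

\subsection{Passage to all parameters}\label{sec:all}

In the affine case we remove the condition on $y$ using Cherednik's shift operators (see \cite{Ch97,Op}, and \cite{BMO} for their geometric meaning). Fix $\lambda\in V_J$ in the root lattice, and put $y^+=y+2\pi\lambda/t$. For large $t$ there is an invertible operator $G(x)$ on $M$ such that:
\begin{enumerate}
\item[(G1)] $G$ is a trigonometric polynomial in $x$, and $G(wx)=\bar wG(x)\bar w^{-1}$ for $w\in W$;
\item[(G2)] $G$ takes solutions with parameter $y$ to solutions with parameter $y^+$;
\item[(G3)] $G^{\pm1}$ are analytic functions of $(y,t^{-1})$ near $V_J\times\{0\}$.
\end{enumerate}
We recall why this holds for every $J$. The connection is the localisation of the module induced from $M$ to the trigonometric Cherednik algebra, and $G$ comes from the intertwiner of translation by $\lambda$. This translation commutes with $W_J$, so the intertwiner relates the characters $\chi_y$ and $\chi_{y^+}$. It is a product of factors of the form $s\pm\kappa c_\alpha/(\chi_y(Y_{\alpha^\vee})+2\pi n/t)$, up to normalisation of the roots. Here $s$ is a simple reflection of the dual affine Weyl group, $n$ is bounded, and $\alpha(\lambda)\neq0$. The last condition implies that $\chi_y(Y_{\alpha^\vee})$ has nonzero real part. As $\kappa$ is imaginary, each factor is regular and invertible near $t^{-1}=0$.

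\begin{prop}\label{prop:limit}
Let $y\in V_J$ and $x\in C$. Then $\cL_{y'}(x)\to\ell_{y'}(x)$ for all $y'\in W_0y$, as $t\to\infty$ outside a discrete set.
\end{prop}

\begin{proof}
In the finite case the system is unchanged under $(x,y)\mapsto(rx,r^{-1}y)$ for $r>0$. So Lemma~\ref{lem:large} gives the result at a point of $C$ far from the walls, and Lemma~\ref{lem:adiabatic} carries it to all of $C$.

Now let $W$ be affine. Choose $r$ so large that Lemma~\ref{lem:large} applies near $y+r\lambda$. After $O(t)$ shifts the parameter $y$ arrives within $O(1/t)$ of $y+r\lambda$, and it stays in a fixed compact subset of $V_J$. We show that convergence can be carried back along these shifts.

\smallskip
\emph{Step 1: $G$ preserves the lines $\cL_{y'}$ and is a scalar multiple of a unitary operator.}
Choose $\mu\in Q^\vee$ so that the numbers $\langle\mu,y'\rangle$ are distinct. Restrict to those $t$ for which the numbers $t\langle\mu,y'\rangle$ are distinct modulo $2\pi$. This excludes a discrete set of $t$, and the condition is preserved by $y\mapsto y^+$.

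Let $\Theta\in H$ be the monodromy of translation by $\mu$ in the tube where $\mathrm{Im}\,\alpha(x)>0$ for all $\alpha>0$. At infinity in this tube, $D_\xi\to Y_\xi$. So $\Theta$ has the same eigenvalues as $e^{itY_\mu}$, and these are simple. The tube lies in $\mathcal U_y$, and $\cL_y$ is invariant under translation by $\mu$ and tends to $M_y$ along each ray. So $\cL_y$ is the eigenline of $\Theta$ with eigenvalue $e^{it\chi_y(Y_\mu)}$. This eigenvalue is unchanged when $y$ is replaced by $y^+$.

By (G1) and (G2), $G$ is an isomorphism of $H$-modules. Hence $G\cL_y=\cL_{y^+}$, and Lemma~\ref{lem:hecke}(1) gives $G\cL_{wy}=\cL_{wy^+}$ for all $w\in W_0$. For large $t$ these lines span $\Sol$ at the final parameter, by Lemma~\ref{lem:large}, and so they span it at every step. An $H$-endomorphism of $\Sol$ preserves the eigenline $\cL_y$, which generates $\Sol$, and so it is a scalar. This applies to $G^*G$, because the $T_s$ are self-adjoint.

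\smallskip
\emph{Step 2: $G$ preserves corrected eigenprojections up to $O(t^{-2})$.}
Let $\Pi_0$ be the orthogonal projection onto $\ell_{y'}$. By Lemma~\ref{lem:prop} there is a unique operator $\Pi_1$, with zero diagonal in the eigenframe, such that $d\Pi_0=i[\omega,\Pi_1]$. It is analytic in $(x,y)$. The operator $\Pi=\Pi_0+t^{-1}\Pi_1$ satisfies
\begin{equation}\label{eq:super}
t^{-1}d\Pi-i[\omega,\Pi]=O(t^{-2}),\qquad \Pi^2-\Pi=O(t^{-2}).
\end{equation}
Let $\Pi^+$ be the same operator at $y^+$. By (G2) and (G3), both $G\Pi G^{-1}$ and $\Pi^+$ are analytic in $t^{-1}$ and satisfy (\ref{eq:super}) for the parameter $y^+$. They have the same constant term $\Pi_0$, since (G2) shows that the constant term of $G$ commutes with $\omega$.

Write their difference as $t^{-1}\Delta+O(t^{-2})$. Then (\ref{eq:super}) gives $[\omega,\Delta]=0$ and $\Pi_0\Delta+\Delta\Pi_0=\Delta$. By Lemma~\ref{lem:simple} the first equation makes $\Delta$ diagonal, and then the second forces $\Delta=0$. So $G\Pi G^{-1}=\Pi^++O(t^{-2})$, uniformly for $y$ in compact sets.

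\smallskip
\emph{Step 3.}
Let $P$ and $P^+$ be the orthogonal projections onto $\cL_{y'}(x)$ and the corresponding line for $y^+$. Step 1 gives $GPG^{-1}=P^+$, and shows that conjugation by $G(x)$ is an isometry. By Step 2,
$$
\|P-\Pi\|=\|P^+-\Pi^+\|+O(t^{-2}).
$$
The total error after $O(t)$ shifts is $O(t^{-1})$. At the final parameter $\|P-\Pi\|\to0$, by Lemma~\ref{lem:large}. So the same holds at $y$.
\end{proof}

\subsection{The monodromy of the eigenlines}\label{sec:main}

\begin{thm}\label{thm:main}
Let $W$ be a finite Coxeter group or an affine Weyl group, with weight function as in the introduction. Let $J\subseteq S_0$ and $y\in V_J$. Then:
\begin{enumerate}
\item[(1)] The Gaudin operators have simple joint spectrum on $M$ at every point of $V^\circ$. Their eigenlines extend to a $W$-equivariant covering of $X$ of degree $|W_0/W_J|$.
\item[(2)] The monodromy of this covering is given by
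$$
\gamma_I\cdot\ell_{y'}=\ell_{\gamma_I\cdot y'}\qquad\text{for all $y'\in W_0y$},
$$
where $\gamma_I\cdot y'$ is as in Definition~\ref{defn:action}.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Lemma~\ref{lem:simple} and Proposition~\ref{prop:cover}.

For (2), evaluate solutions at $x(u_0)$, and let $t\to\infty$ as in Proposition~\ref{prop:limit}. For large $t$ the lines $\cL_{y'}$ are linearly independent, since they converge to orthogonal lines.

Let $y''\in W_0y$ satisfy $\alpha_s(y'')\geq0$ for all $s\in I$, and put $K=\{s\in I\mid\alpha_s(y'')=0\}$. Let $W_I^K$ be the set of minimal length representatives of $W_I/W_K$. Choose a nonzero $\psi\in\cL_{y''}$. By Lemma~\ref{lem:hecke},
$$
T_s\psi=-q^{-\varphi(s)}\psi\quad(s\in K),\qquad \CC\,T_v\psi=\cL_{\bar vy''}\quad(v\in W_I^K).
$$
So the vectors $T_v\psi$, $v\in W_I^K$, form a basis of an $H_I$-submodule. Let $(m_{v',v})$ be the matrix of $\tw$ in this basis. If $v\in W_I^K$ and $1\neq w\in W_K$, then $T_{vw}\psi=\pm q^{-\varphi(w)}T_v\psi$. Lemma~\ref{lem:rho} therefore shows that $\rho_I$ preserves $W_I^K$ and that
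\begin{equation}\label{eq:product}
|m_{\rho_I(v),v}\,m_{v,\rho_I(v)}|\to1 .
\end{equation}

The product in (\ref{eq:product}) does not change when the basis vectors are rescaled, so we may rescale them to unit length. By Proposition~\ref{prop:limit}, the rescaled basis converges up to phases to an orthonormal set of eigenvectors. By Proposition~\ref{prop:crossing}, the rescaled entry $m_{v',v}$ is bounded, and it tends to $0$ unless $\gamma_I\cdot\ell_{\bar vy''}=\ell_{\bar v'y''}$. Comparing with (\ref{eq:product}), this equality must hold for $v'=\rho_I(v)$. Every point of $W_0y$ has the form $\bar vy''$, so (2) follows.
\end{proof}

\begin{cor}
Let $W$ be finite and let $y$ be regular and dominant. Label the eigenlines in $\CC W$ by $\ell_w=\ell_{wy}$. Then the monodromy action of $\cact(W)$ is the Losev--Bonnaf\'e action (\ref{eq:LB}).
\end{cor}

\begin{proof}
An element $w'$ has minimal length in $W_Iw'$ if and only if $\alpha_s(w'y)>0$ for all $s\in I$. So Definition~\ref{defn:action} reduces to (\ref{eq:LB}).
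\end{proof}

Now let $W$ be affine, and take $J=\emptyset$ and $c_\alpha=1$. With $z^\alpha=e^{2\pi i\alpha(x)}$ we have
$$
D_\xi=Y_\xi+2\pi i\sum_{\alpha>0}\alpha(\xi)\frac{z^\alpha}{1-z^\alpha}s_\alpha .
$$
Let $\mathcal B$ be the flag variety of the group with coroots $\Phi$. By~\cite{BMO}, up to adding scalars these are the operators of equivariant quantum multiplication by divisors on $T^*\mathcal B$. Here the weight of the symplectic form is imaginary, the torus parameter $y$ is real, and real $x$ corresponds to the compact torus of quantum parameters.

The lowest two-sided cell of $W$ has one right cell for each Weyl chamber. That cell contains every $w$ such that $wC$ lies sufficiently deep in the chamber~\cite{Shi}. Write $\Gamma_{y'}$ for the right cell attached to the chamber containing $y'$.

\begin{cor}\label{cor:springer}
For every real regular $y$, the map $\ell_{y'}\mapsto\Gamma_{y'}$ is a bijection from the eigenlines of quantum multiplication on $T^*\mathcal B$ to the right cells in the lowest two-sided cell. It takes the monodromy action of $\cact(W)$ to the Losev--Bonnaf\'e action.
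\end{cor}

\begin{proof}
Let $wC$ lie deep in the chamber of $y'$, and write $w=vw'$ as in (\ref{eq:LB}). Then $w'C$ lies deep in the chamber of $y''=\bar v^{-1}y'$. It also lies on the positive side of the walls of $I$, so $\alpha_s(y'')>0$ for $s\in I$. Hence $\rho_I(v)w'C$ lies deep in the chamber of $\gamma_I\cdot y'$. Thus $\gamma_I\cdot\Gamma_{y'}=\Gamma_{\gamma_I\cdot y'}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{The $\tilde{\mathsf A}_2$ example}\label{sec:example}

Let $W$ have type $\tilde{\mathsf A}_2$ and let $y$ be regular. There are six eigenlines, one for each Weyl chamber.

The involutions $\rho_{\{s\}}$ are trivial, so the generators $\gamma_{\{s\}}$ fix every eigenline. For $I=\{s_i,s_j\}$, the involution $\rho_I$ fixes $1$ and $\sw_I$, and sends each other $v\in W_I$ to $v\sw_I$; see \cite[Section~3.4]{DP}. So $\gamma_I$ fixes the two Weyl chambers on which $\alpha_{s_i}$ and $\alpha_{s_j}$ have the same sign, and sends each of the other four to its opposite.

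By Corollary~\ref{cor:springer}, the six eigenlines of quantum multiplication on the cotangent bundle of the flag variety of $\mathbb C^3$ form three orbits under real monodromy. Each orbit is a pair of opposite chambers. This matches the orbits of size two in the lowest cell found in \cite[Proposition~3.16]{DP}.

\end{document}
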